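\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\p}{\mathfrak p}
\newcommand{\h}{\mathfrak h}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Yb}{\overline Y}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

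\begin{document}

\title{Real quadratic singular moduli over function fields and harmonic cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a global function field with two distinguished places. We prove the analogue for $F$ of the conjectures of H. Darmon and J. Vonk on rigid meromorphic cocycles, in any characteristic and at any level. Up to powers, the values of these cocycles at real quadratic points of Drinfeld's half plane lie in composita of ring class fields. They obey a reciprocity law, they factor according to intersection numbers of closed geodesics, and they separate conjugate points. The proof uses harmonic cochains on the tree at one place with values in the divisors on the half plane at the other.
\end{abstract}

\noindent{\bf Introduction}\\
Let $F$ be a global function field and let $\p$ and $\infty$ be two different places of $F$. Put $K=F_\p$, let $C$ be a completed algebraic closure of $K$, and let $\Omega=\PP^1(C)-\PP^1(K)$ be Drinfeld's half plane. A quadratic extension of $F$ is called \emph{real} if $\infty$ splits in it. In the basic example, $F=\Fq(t)$, the place $\infty$ is the pole of $t$, and $\p$ is given by an irreducible polynomial $P$. The group $PGL_2(\Fq[t,1/P])$ is then the counterpart of Ihara's group $SL_2(\Z[1/p])$. Its orbits in $\Omega$ are not discrete, so its invariant meromorphic functions are constant.

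Drinfeld \cite{Drinfeld} described the cohomology of $\Omega$ by harmonic cochains on the Bruhat--Tits tree. The combinatorial half of his description is the isomorphism
\begin{equation}\label{St}
\mathfrak{Harm}(L)\cong\Hom(\mathrm{St},L),
\end{equation}
which Y. A\"it Amrane \cite{AA} extended to all dimensions and all coefficient modules $L$. For discrete groups, harmonic cochains lead to theta functions and Jacobians \cite{GR}, and so to Heegner points. H. Darmon \cite{Darmon} proposed to use Ihara's group in the same way, in order to reach the class fields of real quadratic fields.

The version of this programme which corresponds to singular moduli is due to Darmon and Vonk \cite{DV}. They consider cocycles $J$ of $SL_2(\Z[1/p])$ with values in the non-zero meromorphic functions on the $p$-adic half plane. The divisors of these cocycles are combinations of the modular symbols
\begin{equation}\label{DVsymbol}
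\{r,s\}\longmapsto\sum_{w\sim\tau}\big((r,s)\cdot(w',w)\big)\,[w].
\end{equation}
Here $w$ runs through the orbit of a real quadratic point $\tau$, $w'$ is the conjugate of $w$, and the coefficient is the intersection number of two hyperbolic geodesics. If $x$ is another real quadratic point and $\ga$ generates its stabilizer, the value of $J$ at $x$ is $J(\ga)(x)$. Darmon and Vonk conjecture that these values lie in composita of ring class fields, satisfy a Shimura reciprocity law, and have factorizations like those of Gross and Zagier \cite{GZ}. Quaternionic versions are studied in \cite{Gehrmann,GMX}, and algebraicity is proved in \cite{DPV} for the Dedekind--Rademacher cocycle, which has neither zeros nor poles. As far as we know, the general conjecture is open and no analogue of it has been proved over a function field.

Over $F$, geodesics in the tree at $\infty$ replace hyperbolic geodesics. The coefficient in (\ref{DVsymbol}) becomes the signed length of their common part,
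\begin{equation}\label{cross}
(r,s)\cdot(w',w)=\ord_\infty\frac{(w'-r)(w-s)}{(w'-s)(w-r)}.
\end{equation}
We call a real quadratic point an RM point, and a finite combination $D$ of orbits of such points an RM divisor. An RM point $x$ has a ring class field $H_x$, and $H_D$ denotes the compositum of these fields over the support of $D$. Values $J[x]$ are taken in $C^\times\otimes\Q$. Precise definitions, for an arbitrary level, are in Section 2. We prove the following.

\medskip
\noindent{\bf Theorem \ref{main}.} Let $F$ have any characteristic. Let $J$ be a rigid meromorphic cocycle with divisor $D$, and let $x$ be an RM point outside the support of $D$. Then
$$J[x]\in(H_DH_x)^\times\otimes\Q.$$
Up to an automorphy factor, $J$ is a canonical class $J_D$, and
$$J_D[x]^\sigma=J_{D^\sigma}[x^\sigma]$$
for every automorphism $\sigma$ fixing the quadratic fields involved. If the field of $x$ does not occur in $D$, the valuation of $J[x]$ at a place prime to $\p$, $\infty$ and the level is a weighted intersection number of closed geodesics attached to a quaternion algebra.

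\medskip
The theorem also says which $D$ occur. There are enough of them to generate the fields in question.

\medskip
\noindent{\bf Corollary \ref{generate}.} Let $x$ be an RM point with field $E$. There is a divisor $D$, involving only quadratic fields other than $E$, such that a power of $J_D[x]$ generates $H_DH_x$ over $H_DE$.

\medskip
The proof identifies the two columns of the following table. In it, $Y_1$ is the Drinfeld modular curve uniformized at $\p$ with Iwahori level at $\infty$.
$$
\begin{array}{l|l}
\text{RM divisor } D & \text{Heegner divisor } \D \text{ on } Y_1\\[2pt]
\text{cocycle } J_D & \text{rational function } f \text{ with divisor } \D\\[2pt]
\text{value } J_D[x] & f(\D_x)^{1/2}
\end{array}
$$
A real quadratic field with a point in $\Omega$ is imaginary with respect to $\p$, so complex multiplication applies to the right column. The main step is to show that \emph{every} cocycle has a power coming from that column. This holds because $\D$ is a harmonic cochain. The argument needs $\infty$ to be non-archimedean, and it proves nothing about the original conjecture over $\Q$.

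Several ingredients come from earlier work. Using two non-archimedean places together is familiar from the function field versions of Darmon's integrals and of the exceptional zero conjecture \cite{Longhi,HL,Pal}. The computation of valuations follows the method of \cite{GZ,Gross}, which Dorman \cite{Dorman} applied to Drinfeld modules.

\medskip
The article has three sections. The first recalls the tree and the modular curves, and lists the results we quote. The second attaches a harmonic cochain to an RM divisor, defines cocycles and their values, and computes intersection numbers. The third compares cocycles with rational functions and proves the theorem.

\section{Bruhat--Tits tree and Drinfeld modular curves}

Put $G=PGL_2$ and $\Ga=G(F)$. Let $F^s$ be the separable closure of $F$ in $C$. Superscripts on the ring of adeles $\A$ indicate omitted places. We fix a compact open subgroup $U$ of $G(\A^{\p,\infty})$, called the level, and put
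$$\Lc=G(\A^{\p,\infty})/U,\qquad \X=\Omega\times\Lc .$$
The set $\Ga\backslash\Lc$ is finite. In the basic example, with $U=\prod_v G(O_v)$, it has one element, with stabilizer $PGL_2(\Fq[t,1/P])$. Working with $\Ga$ on $\X$ is then the same as working with this stabilizer on $\Omega$.

\subsection{Bruhat--Tits tree}

Let $\V$ and $\E$ be the sets of vertices and oriented edges of the tree of $G(F_\infty)$. An edge $e$ has origin $\alpha(e)$, terminus $\beta(e)$ and opposite $\bar e$. Each vertex is the origin of $q_\infty+1$ edges. The set of ends is $\PP^1(F_\infty)$.

\medskip\noindent{\bf Harmonic cochains.}
A function $\h$ from $\E$ to an abelian group is a harmonic cochain if
$$\h(\bar e)=-\h(e)\quad(e\in\E),\qquad \sum_{\alpha(e)=v}\h(e)=0\quad(v\in\V).$$

\noindent{\bf Geodesics.}
Let $a$ and $b$ be vertices or ends. Define $\h_{a,b}(e)$ to be $1$ if $e$ lies on the oriented path from $a$ to $b$, $-1$ if $\bar e$ does, and $0$ otherwise. Then $\h_{a,b}+\h_{b,c}=\h_{a,c}$. If $a$ and $b$ are ends, $\h_{a,b}$ is harmonic; under (\ref{St}) it is a difference of two Dirac measures. We put
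$$(\h,\h')=\tfrac12\sum_{e\in\E}\h(e)\h'(e)$$
whenever the sum is finite. For four distinct ends, $(\h_{r,s},\h_{w',w})$ is the signed distance between the projections of $w'$ and $w$ on the path from $r$ to $s$. Moving $(r,s)$ to $(0,\infty)$ shows that it equals (\ref{cross}).

\subsection{Drinfeld modular curves}

{\bf The two curves.}
The group $\Ga$ acts discontinuously on $\X\times\V$ and on $\X\times\E$. The stabilizers are finite of bounded order, and trivial outside a discrete set. The quotients
$$Y_0=\Ga\backslash(\X\times\V),\qquad Y_1=\Ga\backslash(\X\times\E)$$
are moduli spaces of rank two Drinfeld modules for the ring of functions regular away from $\p$, divided by the action of the centre. They are smooth affine curves over $F$, with smooth compactifications $\Yb_0$ and $\Yb_1$; see \cite{Drinfeld,Gekeler}. The maps $\alpha$, $\beta$ and $e\mapsto\bar e$ give finite maps $\alpha,\beta:Y_1\to Y_0$ and an involution $w$ of $Y_1$, all defined over $F$.

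By strong approximation for $SL_2$, the stabilizer of $(g,v)\in\Lc\times\V$ is transitive on the edges leaving $v$. Hence $\alpha$ and $\beta$ are bijective on geometric components, and have degree $q_\infty+1$ on each of them.

\medskip\noindent{\bf Divisors and functions.}
Divisors on $\X$ are locally finite. All of them are principal \cite[\S2.7]{FvdP}. An invariant divisor $\sum n_z[z]$ on $\X\times\E$, supported on finitely many orbits, is the inverse image of the $\Q$-divisor on $Y_1$ with coefficients $n_z/|\Ga_z|$. We identify the two, and do the same for $Y_0$.

``Degree zero'' always means degree zero on each geometric component. Let $b$ be a $\Q$-divisor of degree zero and $f$ a rational function whose divisor is disjoint from $b$. Then $f(b)\in C^\times\otimes\Q$ depends only on $b$ and $\dv f$.

A rational function $f$ on $Y_1$ over $C$ gives a family $(f_e)_{e\in\E}$ of meromorphic functions on $\X$ with $f_{\ga e}=\ga f_e$. Here $(\ga h)(z)=h(\ga^{-1}z)$. We call $f$ \emph{alternating} if $f\cdot w^*f=1$.

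\medskip\noindent{\bf Results that we quote.}

\smallskip\noindent{\bf (M1)} A divisor of degree zero supported at the cusps has finite order in the Jacobian \cite{Gekeler2}.

\smallskip\noindent{\bf (M2)} The eigenvalues of the Hecke operator $T_\infty=\alpha_*\beta^*$ on $\Jac(\Yb_0)$ have absolute value at most $2\sqrt{q_\infty}$. This follows from the congruence relation and Weil's theorem \cite{Drinfeld}. In particular, $T_\infty-q_\infty-1$ is an isogeny.

\smallskip\noindent{\bf (M3)} (Complex multiplication, \cite{Drinfeld,Hayes}.) Let $\tau\in\Omega$ generate a separable quadratic extension $E$ of $F$. Let $\varphi_\tau(a)\in GL_2(F)$ be the matrix with eigenvalue $a\in E^\times$ on the column $(\tau,1)$. For $h\in G(\A^\p)$, the point $[\tau,h]$ of $Y_1$ is defined over $E^{\rm ab}$. With the appropriate sign convention for the Artin map, an idele $s$ of $E$ sends it to $[\tau,\varphi_\tau(s^\p)h]$.

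\smallskip\noindent{\bf (M4)} (Reduction, \cite{Drinfeld,Gekeler3}.) Let $\ell\ne\p$ be a place. Let $\mathcal K\subset GL_2(\A^\p)$ be a sufficiently small principal congruence subgroup of level prime to $\ell$. The moduli scheme $M$ of level $\mathcal K$ has a smooth compactification over $O_\ell$.

A module with complex multiplication by a separable quadratic field $E$ has potentially good reduction. If $\ell$ splits in $E$, the reduction has endomorphism algebra $E$. Otherwise it is supersingular. The supersingular modules form one isogeny class, whose endomorphism algebra is the quaternion algebra $B$ ramified at $\p$ and $\ell$.

By the Serre--Tate theorem for Drinfeld modules, the points of $M$ with supersingular reduction form the set
$$B^\times\backslash\big(\widetilde{\mathcal N}\times GL_2(\A^{\p,\ell})/\mathcal K^\ell\big),$$
compatibly with the Hecke action away from $\ell$ and with the centre. Here $\widetilde{\mathcal N}$ is the Lubin--Tate space of height two, a union of open unit discs indexed by $\Z$. Each disc maps isomorphically onto a residue disc of $M$.

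\subsection{The cusps}

\begin{lem}\label{gaga}
Every analytic line bundle on $Y_0$ has a meromorphic section with finite divisor. A meromorphic function on $Y_1$ with finite divisor is rational.
\end{lem}
\begin{proof}
A cusp has a punctured neighbourhood $0<|s|\le\epsilon$. This space is quasi-Stein, so a line bundle on it has a non-zero section. The zeros $a_i$ of the section are finite in number or tend to $0$. Dividing by $\prod(1-a_i/s)$ gives a trivialization. So the bundle extends to $\Yb_0$, and GAGA gives the first assertion.

An invertible function on such a neighbourhood has the form $cs^k(1+h)$ with $|h|<1$ everywhere. The Laurent series of $h$ then has no negative terms. So the function is meromorphic at the cusp, and GAGA gives the second assertion.
\end{proof}

\begin{lem}\label{units}
There is a homomorphism $\nu$ from the group of alternating units on $Y_1$ to $\Q^{\Ga\backslash\Lc}$ with the following property. If $\nu(f)=0$, a positive power of $f$ equals $\beta^*a/\alpha^*a$ for some unit $a$ on $Y_0$.
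\end{lem}
\begin{proof}
The cusps of $Y_0$ are the orbits of triples $y=(c,g,v)$ in $\PP^1(F)\times\Lc\times\V$, and similarly for $Y_1$. Let $e$ be the edge leaving $v$ towards $c$. Put $\tilde y=(c,g,e)$ and $y^+=(c,g,\beta(e))$. Every cusp of $Y_1$ is $\tilde y$ or $w\tilde y$ for a unique cusp $y$.

The stabilizer of $y$ fixes $e$, so $\alpha$ is unramified at $\tilde y$. By strong approximation for the additive group, the stabilizer of $y^+$ is transitive on the $q_\infty$ edges which enter $\beta(e)$ and point towards $c$. So $\beta$ has ramification index $q_\infty$ at $\tilde y$. If $b$ is a cuspidal $\Q$-divisor on $\Yb_0$, the coefficient of $\beta^*b-\alpha^*b$ at $\tilde y$ is therefore
$$q_\infty\, b(y^+)-b(y).$$
This linear function of $b$ is injective, as one sees at a cusp where $|b(y)|$ is largest among the periodic points of $y\mapsto y^+$: there $b$ must vanish, and then it vanishes at all their iterated preimages. So it is bijective. Since $\dv f$ and $\beta^*b-\alpha^*b$ both change sign under $w$, there is a unique $b$ with
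$$\dv f=\beta^*b-\alpha^*b .$$
Taking degrees shows that the degree of $b$ on the component of $(g,v)$ does not change when $v$ is replaced by a neighbour. It is thus a function on $\Ga\backslash\Lc$, and we call it $\nu(f)$.

Suppose $\nu(f)=0$. By (M1), a multiple of $b$ is the divisor of a unit. So a power of $f$ has the required form up to a locally constant alternating factor $f'$. As $\alpha$ is bijective on components, $f'=\alpha^*a'$ with $a'$ locally constant. Then $f'^2=f'/w^*f'=\alpha^*a'/\beta^*a'$ has the required form too.
\end{proof}

\section{Harmonic cochains and rigid meromorphic cocycles}

\subsection{RM divisors and harmonic cochains}

\begin{defi}
An RM point is a triple $x=(\tau,g,\iota)$, where $(\tau,g)\in\X$, the field $E_x=F(\tau)$ is quadratic over $F$, and $\iota:E_x\to F_\infty$ is an $F$-embedding.
\end{defi}

The field $E_x$ is then separable and real, and $\p$ does not split in it. We also write $x$ for the point $(\tau,g)$. We write $\bar x$ for the same point with the other embedding. If $\tau'$ is the conjugate of $\tau$, put
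$$\h_x=\h_{\iota\tau',\iota\tau}.$$
The path from $\iota\tau'$ to $\iota\tau$ is the \emph{axis} of $x$. By the unit theorem, the stabilizer $\Ga_x\subset E_x^\times/F^\times$ acts on the axis by translations, with finite kernel and infinite image.

An \emph{RM divisor} is a finite sum $D=\sum n_i[x_i]$ of $\Ga$-orbits of RM points, with integer coefficients, subject to the relation $[\bar x]=-[x]$. Its support $|D|$ is a subset of $\X$. We attach to it the divisor $\D=\sum n_i\D_{x_i}$ on $\X\times\E$, where the part of $\D_x$ above an edge $e$ is
$$\D_x(e)=\sum_{y\in\Ga x}\h_y(e)\,[y].$$
This is an invariant divisor supported on finitely many orbits. As a $\Q$-divisor on $Y_1$, it is
\begin{equation}\label{heegner}
\D_x=\sum_{e\in\Ga_x\backslash\E}\frac{\h_x(e)}{|\Ga_{x,e}|}\,[x,e].
\end{equation}
Every $\h_y$ is harmonic, so $e\mapsto\D(e)$ is a harmonic cochain with values in the divisors on $\X$. On the modular curves this reads
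\begin{equation}\label{harmonic}
w^*\D=-\D,\qquad \alpha_*\D=0.
\end{equation}
In particular, $\D$ has degree zero. We call $D$ \emph{principal} if $\D$ is zero in $\Jac(\Yb_1)(C)\otimes\Q$.

\medskip\noindent{\bf The Galois action.}
Let $x=(\tau,g,\iota)$ and $E=E_x$. An idele $s$ of $E$ sends $x$ to $s*x=(\tau,\varphi_\tau(s^{\p,\infty})g,\iota)$. The stabilizer of the orbit $[x]$ is the open subgroup
$$E^\times\cdot E_\p^\times\cdot E_\infty^\times\cdot\varphi_\tau^{-1}(gUg^{-1}).$$
Let $H_x$ be its class field. For $\sigma\in\Gal(F^s/E)$, put $[x^\sigma]=[s*x]$, where $s$ induces $\sigma$ on $H_x$. In the basic example, $H_x$ is the ring class field of the order of the lattice $R\tau+R$, where $R=\Fq[t,1/P]$.

\begin{lem}\label{galois}
For $\sigma\in\Gal(F^s/E_x)$ we have $\D_x^\sigma=\D_{x^\sigma}$.
\end{lem}
\begin{proof}
Choose an idele $s$ which acts as $\sigma$ on $H_x$ and on the points in (\ref{heegner}). By (M3), $\sigma$ sends $[x,e]$ to $[s*x,\varphi_\tau(s_\infty)e]$. The points $x$ and $s*x$ have the same stabilizer and the same oriented axis, and $\varphi_\tau(s_\infty)$ acts on this axis by a translation. So the coefficients in (\ref{heegner}) correspond.
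\end{proof}

\noindent{\bf Hecke operators.}
Let $\mathfrak l$ be a place such that $U=G(O_{\mathfrak l})\times U^{\mathfrak l}$. The Hecke operator $T_{\mathfrak l}$ acts through the factor $\Lc$. It acts on RM divisors without introducing new quadratic fields, and it commutes with $D\mapsto\D$.

\begin{lem}\label{hecke}
There is a non-zero polynomial $Q$ with integer coefficients such that $Q(T_{\mathfrak l})D$ is principal for all $D$. Moreover, $Q(T_{\mathfrak l})D\ne0$ if $D\neq0$.
\end{lem}
\begin{proof}
Take for $Q$ the characteristic polynomial of $T_{\mathfrak l}$ on $\Jac(\Yb_1)$. For an RM point $(\tau,g)$, the component $g_{\mathfrak l}$ is a vertex of the tree at $\mathfrak l$. Consider its distance from the subtree of lattices stable under the maximal order of $F(\tau)\otimes F_{\mathfrak l}$. This subtree is a vertex, an edge or a line. The distance is $\Ga$-invariant, so it attains a maximum on $|D|$. Start from a point where it does, and move $\deg Q$ steps away from the subtree. At the new point, the coefficient of $Q(T_{\mathfrak l})D$ equals the coefficient of $D$ at the starting point, which is not zero.
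\end{proof}

\noindent{\bf Modular symbols.}
For $a,b\in\V\cup\PP^1(F)$, put
$$D\{a,b\}=\tfrac12\sum_e\h_{a,b}(e)\D(e)=\sum_in_i\sum_{y\in\Ga x_i}(\h_{a,b},\h_y)\,[y].$$
When $a$ and $b$ are ends, this is the symbol defined by (\ref{DVsymbol}) and (\ref{cross}).

\begin{lem}
The sum $D\{a,b\}$ is locally finite. It satisfies $D\{a,b\}+D\{b,c\}=D\{a,c\}$ and $\ga D\{a,b\}=D\{\ga a,\ga b\}$.
\end{lem}
\begin{proof}
Let $W\subset\X$ be an affinoid. Let $\Ga'$ be the intersection of $\Ga$ with a compact open subgroup of $G(\A^\infty)$. The set of $\ga$ with $\ga x_i\in W$ is relatively compact in $G(\A^\infty)$. So $|D|\cap W$ lies in finitely many $\Ga'$-orbits. The edges of the corresponding axes also lie in finitely many $\Ga'$-orbits, and their stabilizers in $\Ga'$ have bounded order. Along a half-line towards a point of $\PP^1(F)$, the orders of these stabilizers tend to infinity. Hence only finitely many edges between $a$ and $b$ contribute on $W$. The two identities are clear.
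\end{proof}

\subsection{Rigid meromorphic cocycles}

Let $\M^\times$ be the group of meromorphic functions on $\X$ which are non-zero on every component. Fix $r\in\PP^1(F)$.

\begin{defi}
A rigid meromorphic cocycle with divisor $D$ is a map $J:\Ga\to\M^\times$ such that
$$J(\ga\delta)=J(\ga)\cdot\ga J(\delta),\qquad \dv J(\ga)=D\{r,\ga r\}.$$
We denote by $\J$ the group of these cocycles, for all RM divisors $D$, modulo the coboundaries of invertible analytic functions.
\end{defi}

Divisors on $\X$ are principal. So any class in $H^1(\Ga,\M^\times)$ whose divisor is cohomologous to $\ga\mapsto D\{r,\ga r\}$ contains such a cocycle. No condition at the cusps is imposed.

Suppose that $[x]$ has coefficient $n$ in $D$, and that $\ga\in\Ga_x$ translates the axis of $x$ by $l$. Then
\begin{equation}\label{order}
\ord_xJ(\ga)=n\,(\h_{r,\ga r},\h_x)=nl .
\end{equation}
In particular, $J$ determines $D$.

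\medskip\noindent{\bf Values.}
If $x\notin|D|$, the map $\ga\mapsto J(\ga)(x)$ is a homomorphism $\Ga_x\to C^\times$. Choose $\ga\in\Ga_x$ which translates the axis in the positive direction, and put
$$J[x]=J(\ga)(x)^{1/[\Ga_x:\langle\ga\rangle]}\in C^\times\otimes\Q .$$
This depends only on the orbit of $x$ and on the class of $J$ in $\J\otimes\Q$. We extend it multiplicatively to RM divisors disjoint from $D$.

\medskip\noindent{\bf Automorphy factors.}
For $k:\Ga\backslash\Lc\to\Z$, the formula
$$j_k(\ga)(z,g)=\big((\ga^{-1})'(z)\big)^{k(g)}$$
defines a cocycle with divisor $0$. If $\ga=\varphi_\tau(\varepsilon)$, its value at $(\tau,g)$ is $(\varepsilon/\varepsilon')^{\pm k(g)}$. For $\ga\in\Ga_x$ of infinite order, $\varepsilon/\varepsilon'$ lies in $E_x$, is a unit away from $\infty$, and is not a root of unity. Every component of $\X$ contains RM points. So $k\mapsto j_k$ extends to an injection of $\Q^{\Ga\backslash\Lc}$ into $\J\otimes\Q$.

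\begin{prop}\label{nontrivial}
Let $J$ have divisor $D\ne0$. Given finitely many real quadratic fields, there is an RM point $x\notin|D|$, whose field is not among them, such that $|J[x]|\neq1$.
\end{prop}
\begin{proof}
Add the fields of $D$ to the given list. Take $(\tau,g)\in|D|$ and an element $\ga_0$ of infinite order in its stabilizer. We work on the component $\Omega\times\{g\}$. By (\ref{order}), $J(\ga_0)$ has a zero or a pole at $\tau$. So every sufficiently small circle $S=\{|z-\tau|=\epsilon\}$ is stable under $\ga_0$, and $|J(\ga_0)|$ is a constant $\rho\ne1$ on it. Choose such a circle which meets $K(\tau)$.

Choose a place $\mathfrak l$ which splits in all the listed fields and at which $gUg^{-1}$ has the factor $G(O_{\mathfrak l})$. By strong approximation away from $\infty$, there is $\delta\in\Ga_g$ with the following two properties. It has a simple fixed point $z\in S$, and its reduction modulo $\mathfrak l$ has no fixed point over the residue field. Then $\mathfrak l$ is inert in $F(z)$, so $z\notin|D|$.

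Let $N$ run through the factorials and put $\ga_N=\ga_0^N\delta$. At $\p$ and at $\mathfrak l$, the element $\ga_0$ lies in a profinite group, so $\ga_0^N\to1$. For large $N$, the element $\ga_N$ therefore has a fixed point $z_N\in S$ with $z_N\to z$, and $\mathfrak l$ is inert in $F(z_N)$. The cocycle relation gives
$$|J(\ga_N)(z_N)|=|J(\delta)(\ga_0^{-N}z_N)|\prod_{i=0}^{N-1}|J(\ga_0)(\ga_0^{-i}z_N)|=|J(\delta)(z)|\,\rho^N$$
for large $N$. This is eventually different from $1$, so $\ga_N$ has infinite order. It lies in a compact subgroup of $G(\A^\infty)$, so it must be hyperbolic at $\infty$. Hence $F(z_N)$ is real, and $(z_N,g)$ is the required point.
\end{proof}

\subsection{Intersection numbers at a third place}\label{third}

Let $\ell\neq\p,\infty$ be a place such that $U=G(O_\ell)\times U^\ell$. Let $\lambda$ be a place of $F^s$ above $\ell$, and let $\ord_\lambda$ extend $\ord_\ell$. With the notation of (M4), put
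$$\Ga_B=B^\times/F^\times,\qquad \X_\ell=(\widetilde{\mathcal N}/F_\ell^\times)\times G(\A^{\p,\infty,\ell})/U^\ell .$$
The group $\Ga_B$ acts on the union of discs $\X_\ell$. It also acts on the tree, since $B$ splits at $\infty$. For two different points $y,y'$ of the same disc, let $m(y,y')$ be the valuation of the difference of their coordinates. For points of different discs, put $m(y,y')=0$.

Let $x$ be an RM point such that $\ell$ does not split in $E_x$. Its Drinfeld module has supersingular reduction at $\lambda$. By (M4), it defines a point $y\in\X_\ell$ and an embedding $E_x\to B$, up to the action of $\Ga_B$. By the Serre--Tate theorem, the stabilizer $\Ga_y\subset\Ga_B$ is the image of $\Ga_x$. Reduction does not change the Tate module at $\infty$. So it carries the oriented axis of $x$ to the axis of $E_x^\times\subset B^\times$. Let $\h_y$ be the harmonic cochain of that axis.

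For RM points $x,x'$ with different fields, define
\begin{equation}\label{Idef}
I_\lambda(x,x')=\sum_{b\in\Ga_y\backslash\Ga_B/\Ga_{y'}}(\h_y,b\h_{y'})\;m(y,by')
\end{equation}
if $\ell$ splits in neither field, and $I_\lambda(x,x')=0$ otherwise. The two axes in a term of (\ref{Idef}) have no common end, because the two fields generate $B$.

The weights are explicit. Suppose that $\ell$ is inert in both fields and that the orders $O$ and $O'$ of $y$ and $y'$ at $\ell$ are maximal. If $y$ and $y'$ lie in the same disc, then by \cite{Gross}
$$m(y,y')=\max\{n\ge1:\ O'\subset O+\ell^{\,n-1}O_{B,\ell}\}.$$
So (\ref{Idef}) is the counterpart of the weighted intersection number of \cite{DV}.

\begin{prop}\label{valuation}
Let $D=\sum n_i[x_i]$, and let $f$ be a rational function on $\Yb_1$, defined over $F^s$, with divisor $\D$. If $E_x$ is different from all the $E_{x_i}$, then
$$\ord_\lambda f(\D_x)=2\sum_in_i\,I_\lambda(x,x_i).$$
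\end{prop}
\begin{proof}
Let $\widetilde U\subset GL_2(\A^\p)$ be the inverse image of the product of $U$ and the stabilizer of an edge. Choose $\mathcal K\subset\widetilde U$ as in (M4). The map $\pi:M\to Y_1$ has degree $k=[\widetilde U:F^\times\mathcal K]$, so
$$f(\D_x)^k=(\pi^*f)(\pi^*\D_x).$$
Extend scalars so that the points and components involved are rational. On the smooth compactification of $M$, the divisor of $\pi^*f$ is the closure of $\pi^*\D$ plus a multiple of the special fibre on each component. As $\pi^*\D_x$ has degree zero, these fibres do not contribute. Hence $k\ord_\lambda f(\D_x)$ is the intersection number of the closures of $\pi^*\D_x$ and $\pi^*\D$.

Two modules with complex multiplication by different fields can have the same reduction only if it is supersingular. In that case $\ell$ splits in neither field, and the intersection number of the two sections is given by $m$.

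By (M4), the supersingular discs of $M$ form a covering of degree $k$ of the quotient groupoid of $\X_\ell\times\E$ by $\Ga_B$. Above a pair $(z,e)$, the multiplicity of $\pi^*\D_x$ is $\h_z(e)$ if $z\in\Ga_By$, and $0$ otherwise. The same holds for $x_i$ and its point $y_i$. The group $\Ga_B$ acts freely on $\Ga_By\times\Ga_By_i$, because the fields are different. Dividing by $k$, we obtain
$$\ord_\lambda f(\D_x)=\sum_in_i\sum_{(z,z')}\sum_{e\in\E}\h_z(e)\h_{z'}(e)\,m(z,z'),$$
where $(z,z')$ runs through $\Ga_B\backslash(\Ga_By\times\Ga_By_i)$. This is the stated formula. It also shows that the sum (\ref{Idef}) is finite.
\end{proof}

\section{Main theorem}

We first pass from rational functions to cocycles, and then from cocycles to rational functions.

\begin{prop}\label{forward}
Let $f$ be an alternating rational function whose divisor on the affine curve $Y_1$ is $\D$. It defines a class $J_f\in\J$ with divisor $D$, and for $x\notin|D|$,
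\begin{equation}\label{value}
J_f[x]=f(\D_x)^{1/2}.
\end{equation}
The map $f\mapsto J_f$ is multiplicative. If $f=\beta^*a/\alpha^*a$ for a unit $a$ on $Y_0$, then $J_f=1$.
\end{prop}
\begin{proof}
Choose a vertex $v_0$ and a function $u_{v_0}\in\M^\times$ with divisor $D\{r,v_0\}$. As we are on a tree, there is a unique family $(u_v)_{v\in\V}$ extending it such that
\begin{equation}\label{primitive}
u_{\beta(e)}=f_e\,u_{\alpha(e)}\qquad(e\in\E).
\end{equation}
It satisfies $\dv u_v=D\{r,v\}$. Since $f_{\ga e}=\ga f_e$, the quotient
$$J_f(\ga)=u_{\ga v}/\ga u_v$$
does not depend on $v$. It is therefore a cocycle, and its divisor is $D\{r,\ga v\}-D\{\ga r,\ga v\}=D\{r,\ga r\}$. Another choice of $u_{v_0}$ changes it by the coboundary of an invertible function. Multiplicativity is clear. For the last assertion, take $u_v=a_v$.

Let $\ga\in\Ga_x$ give the smallest positive translation, and let $v$ lie on the axis of $x$. The functions $u_v$ are finite and non-zero at $x$, so
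$$J_f(\ga)(x)=\frac{u_{\ga v}(x)}{u_v(x)}=\prod_ef_e(x),$$
the product being over the edges from $v$ to $\ga v$. These edges represent the $\Ga_x$-orbits of positive edges of the axis. Each has a stabilizer of order $[\Ga_x:\langle\ga\rangle]$ in $\Ga_x$. The opposite edges contribute the same factor to $f(\D_x)$, because $f$ is alternating. Now (\ref{value}) follows from (\ref{heegner}).
\end{proof}

\begin{prop}\label{backward}
Let $J$ be a rigid meromorphic cocycle with divisor $D$. There are an integer $m\geq1$ and an alternating rational function $f$, with divisor $m\D$ on $Y_1$, such that $J^m=J_f$.
\end{prop}
\begin{proof}
Let $\Delta$ be the divisor on $\X\times\V$ whose part above $v$ is $D\{r,v\}$. We have
$$\dv J(\ga)+\ga D\{r,v\}=D\{r,\ga v\}.$$
So the rule $(\ga*u)_{\ga v}=J(\ga)\cdot\ga u_v$ defines an action of $\Ga$ on the line bundle $\mathcal O(-\Delta)$. Let $m$ be a common multiple of the orders of the stabilizers. The norm of a local generator under a stabilizer is invariant. Hence $\mathcal O(-m\Delta)$ descends to an analytic line bundle on $Y_0$. By Lemma \ref{gaga}, there is a family $(u_v)$ in $\M^\times$ such that
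\begin{equation}\label{section}
u_{\ga v}=J(\ga)^m\,\ga u_v,\qquad \dv u=m\Delta+b,
\end{equation}
where $b$ comes from a finite divisor on $Y_0$.

Define $f_e$ by (\ref{primitive}). By (\ref{section}), $f$ is an alternating meromorphic function on $Y_1$, and
$$\dv f=m\D+\beta^*b-\alpha^*b .$$
By Lemma \ref{gaga}, $f$ is rational.

It remains to remove $b$. Apply $\alpha_*$ to the last equation. By the harmonicity relation (\ref{harmonic}), the term $m\D$ disappears, and
$$\dv(\mathrm{Norm}_\alpha f)=(T_\infty-q_\infty-1)\,b .$$
Every component of $\Yb_0$ has a cusp. So (M1) identifies $\Pic(Y_{0,C})\otimes\Q$ with $\Jac(\Yb_0)(C)\otimes\Q$, compatibly with $T_\infty$. By (M2), $T_\infty-q_\infty-1$ is invertible on this space. Therefore $nb=\dv a$ for some $n\geq1$ and some rational function $a$ on $Y_0$. Replace $m$ by $mn$ and $u$ by $u^n/a$. Then (\ref{section}) holds with $b=0$, and it says that $J^m=J_f$.
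\end{proof}

\begin{theo}\label{main}
Let $D=\sum n_i[x_i]$ be an RM divisor, and let $H_D$ be the compositum of the fields $H_{x_i}$.
\begin{enumerate}
\item A positive multiple of $D$ is the divisor of a rigid meromorphic cocycle if and only if $D$ is principal. In that case there is a canonical class $J_D\in\J\otimes\Q$, multiplicative in $D$. Every cocycle with divisor $D$ equals $J_D\,j_k$ in $\J\otimes\Q$, for a unique $k\in\Q^{\Ga\backslash\Lc}$.
\item If $J$ has divisor $D$ and $x\notin|D|$, then $J[x]\in(H_DH_x)^\times\otimes\Q$.
\item Let $D$ be principal and $x\notin|D|$. If $\sigma\in\Gal(F^s/F)$ is the identity on $E_x$ and on all the $E_{x_i}$, then $D^\sigma$ is principal and
$$J_D[x]^\sigma=J_{D^\sigma}[x^\sigma].$$
\item If $D$ and $D'$ are principal with disjoint supports, then $J_D[D']=J_{D'}[D]$.
\item Let $J$ have divisor $D$, and let $E_x$ be different from all the $E_{x_i}$. For every place $\lambda$ as in \S\ref{third},
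$$\ord_\lambda J[x]=\sum_in_i\,I_\lambda(x,x_i).$$
In particular, $J[x]$ is a unit at $\lambda$ if $\ell$ splits in $E_x$, or in all the $E_{x_i}$.
\end{enumerate}
\end{theo}
\begin{proof}
1. Suppose that a multiple of $D$ is the divisor of a cocycle. By Proposition \ref{backward}, a multiple of $\D$ is linearly equivalent on $\Yb_1$ to a cuspidal divisor. That divisor has degree zero, so $D$ is principal by (M1).

Conversely, let $m\D$ be the divisor of a function $f$ on the complete curve $\Yb_1$. By (\ref{harmonic}), we may replace $f$ by $f/w^*f$ and $m$ by $2m$, and so assume that $f$ is alternating. Put
$$J_D=J_f^{1/m}.$$
For a given $m$, two choices of $f$ differ by a locally constant alternating function. Its square has the form $\beta^*a/\alpha^*a$, as we saw in the proof of Lemma \ref{units}. So $J_D$ is well defined and multiplicative.

Let $\J_0\subset\J$ be the group of classes with divisor $0$. By Proposition \ref{backward}, $\J_0\otimes\Q$ is spanned by the $J_f$ with $f$ an alternating unit. By Lemma \ref{units} and Proposition \ref{forward}, the image of such a $J_f$ in $\J_0\otimes\Q$ depends only on $\nu(f)$. So the dimension of $\J_0\otimes\Q$ is at most $|\Ga\backslash\Lc|$. The $j_k$ form a subspace of exactly this dimension, so they exhaust it.

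\smallskip
2 and 3. By (M3), the points of $\D$ are defined over $F^s$. So $m\D$ is the divisor of a function $f$ defined over $F^s$. Since $f(\D_x)$ depends only on the divisor of $f$, formula (\ref{value}) gives
\begin{equation}\label{key}
J_D[x]=f(\D_x)^{1/2m}\in(F^s)^\times\otimes\Q .
\end{equation}
By Lemma \ref{galois}, the divisor of $f^\sigma$ is the one attached to $mD^\sigma$, and $f(\D_x)^\sigma=f^\sigma(\D_{x^\sigma})$. This proves 3.

In particular, $J_D[x]$ is fixed by $\Gal(F^s/H_DH_x)$. Taking a norm shows that it lies in $(H_DH_x)^\times\otimes\Q$. The value $j_k[x]$ lies in $E_x^\times\otimes\Q$. So 2 follows from 1.

\smallskip
4. This is (\ref{key}) together with Weil's reciprocity law on $\Yb_1$.

\smallskip
5. The value $j_k[x]$ is a unit at $\lambda$, so we may take $J=J_D$. Apply Proposition \ref{valuation} to $mD$ and use (\ref{key}).
\end{proof}

\begin{cor}\label{generate}
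Let $x$ be an RM point with field $E$. There is a principal RM divisor $D$, involving only fields different from $E$, such that the absolute values $|J_D[x^\sigma]|$, for $\sigma\in\Gal(H_x/E)$, are pairwise distinct. Any element of $H_DH_x$ which represents a positive power of $J_D[x]$ generates $H_DH_x$ over $H_DE$.
\end{cor}
\begin{proof}
Let $\langle\ ,\ \rangle$ be N\'eron's local pairing above $\p$, on divisors of degree zero on $\Yb_1$ with disjoint supports \cite{Gross2}. We normalize it by $\langle\dv f,b\rangle=\log|f(b)|$. It is symmetric and satisfies the projection formula. The correspondence $T_{\mathfrak l}$ equals its transpose. So the operator $Q=Q(T_{\mathfrak l})$ of Lemma \ref{hecke} is self-adjoint.

Let $x'$ and $x''$ be two different conjugates of $x$. By Lemma \ref{hecke}, the divisor $D'=Q([x']-[x''])$ is principal and non-zero. By Proposition \ref{nontrivial}, there is an RM point $z$ with $E_z\ne E$ and $|J_{D'}[z]|\neq1$. By (\ref{key}),
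\begin{align*}
2\log\left|\frac{J_{Q[z]}[x']}{J_{Q[z]}[x'']}\right|
&=\langle Q\D_z,\D_{x'}-\D_{x''}\rangle\\
&=\langle Q(\D_{x'}-\D_{x''}),\D_z\rangle=2\log|J_{D'}[z]|\ne0 .
\end{align*}
Consider the group of principal divisors which do not involve $E$. We have shown that each of the linear forms $D\mapsto\log|J_D[x']/J_D[x'']|$ is non-zero on it. There are finitely many such forms, so some $D$ lies outside all their kernels.

By part 3 of the theorem, a non-trivial element $\sigma$ of $\Gal(H_DH_x/H_DE)$ sends $J_D[x]$ to $J_D[x^\sigma]\neq J_D[x]$. This proves the last assertion.
\end{proof}

\noindent{\bf An example.}
Take the basic example with $P=t$ and $q$ odd, and put $T=1/t$. The curve $Y_1$ classifies Drinfeld $\Fq[T]$-modules of rank two with a submodule of order $q$ killed by $T$. Such a pair can be written uniquely in the form
$$\phi_T=(T+X\,\mathrm{Fr})(1-\mathrm{Fr}),$$
with submodule $\Fq$. So $Y_1$ has genus zero, with coordinate $X$, and every RM divisor is principal.

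For $a\in\Fq^\times$, let $x_a$ be the RM point $\tau_a=\sqrt{1+aT}$. Its Drinfeld module is the Carlitz module of $\Fq[\tau_a]$, for which
$$\phi_T=a^{-1}(\tau_a+1+\mathrm{Fr})(\tau_a-1+\mathrm{Fr}).$$
Rescaling the kernel of either factor to $\Fq$ gives, for one of the two orientations,
$$\D_{x_a}=[X_a]-[T^{q+1}/X_a],\qquad X_a=-a^{-1}(\tau_a-1)^{q+1}.$$
For $a\ne b$, formula (\ref{key}) is then the square root of a cross ratio:
$$J_{[x_a]}[x_b]=T^{(q+1)/2}\,\frac{X_a-X_b}{X_aX_b-T^{q+1}} .$$

\end{document}
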